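\documentclass[11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\Cb}{\mathbb C}\newcommand{\Hb}{\mathbb H}\newcommand{\Db}{\mathbb D}
\newcommand{\Sc}{\mathcal S}\newcommand{\Fc}{\mathcal F}\newcommand{\Lc}{\mathcal L}
\newcommand{\Nc}{\mathcal N}\newcommand{\Ec}{\mathcal E}\newcommand{\Oc}{\mathcal O}
\newcommand{\pf}{\mathfrak p}\newcommand{\qf}{\mathfrak q}\newcommand{\lf}{\mathfrak l}
\newcommand{\e}{\mathbf e}\newcommand{\qq}{\mathbf q}\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\SO}{SO}
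\DeclareMathOperator{\tr}{Tr}\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\CT}{CT}\DeclareMathOperator{\cha}{Char}

\begin{document}
\title{An Odd Theta Series and a Conjecture of Gross--Zagier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the theorems of Bruinier, Li and Yang on the algebraicity and factorization of CM values of higher Green functions, and hence of the Gross--Zagier algebraicity conjecture. The main tool is a theta series without zeros that changes sign under an adelic involution. Dividing by it expresses a single CM value through rational functions on an auxiliary Shimura variety. This proves algebraicity for every CM field.
\end{abstract}
\maketitle

\section{Introduction}
In 1998, Borcherds described a simple way to move a regularized theta integral from one lattice to a larger one \cite[\S8]{Bor98}. One multiplies the kernel by a difference of definite theta series that has no zero in $\Hb$, and divides the input by the same function. We show that a variant of this embedding trick over a totally real field suffices to prove the algebraicity of higher Green functions at a single CM point.

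\subsection{The Algebraicity Problem of Gross and Zagier}
Let $r\ge1$, and let $f=\sum c(m)q^m$ be a weakly holomorphic form of weight $-2r$ on $\Gamma_0(N)$ with poles only at $\infty$. Let $R_N\subset M_2(\Z)$ consist of the matrices with lower left entry divisible by $N$, and let $\mathsf Q_r$ be the Legendre function of the second kind. Put
\[
G_{r+1,f}(z_1,z_2)=-2\sum_{m\ge1}c(-m)m^r\sum_{\gamma\in R_N,\ \det\gamma=m}\mathsf Q_r\bigl(\cosh \operatorname{dist}(z_1,\gamma z_2)\bigr).
\]

\begin{conjecture}[\cite{GZ86,GKZ87}]\label{conj}
Suppose that all $c(m)$ are rational. Let $z_1,z_2$ be CM points of discriminants $d_1,d_2$, with $(z_1,z_2)$ on no Hecke correspondence $T_m$ for which $c(-m)\ne0$. Then $|d_1d_2|^{r/2}G_{r+1,f}(z_1,z_2)=\log|\alpha|$ for some $\alpha\in\overline\Q^\times$.
\end{conjecture}

Bruinier, Li and Yang \cite{BLY} completed the proof of this conjecture, working in the following setting. Let $(V,Q)$ be a rational quadratic space of signature $(n,2)$, let $L\subset V$ be an even lattice, and let $K\subset\operatorname{GSpin}(V)(\hat\Q)$ be a compact open subgroup fixing $\hat L$ and acting trivially on $L^\vee/L$. Let $r\ge0$, and let $f\in M^!_{1-n/2-2r,L}$ have rational Fourier coefficients. We regard $f$ as taking values in Schwartz functions on $\hat V=V\otimes\hat\Q$, and write
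\[
f(\tau,x)=\sum_m c(m,x)q^m,\qquad x\in\hat V .
\]
Its regularized theta lift $\Phi^r_f$, recalled in \eqref{eq:lift}, is a higher Green function on the Shimura variety $X_K$, singular along a special divisor $Z_f$.

Let $F\subset\R$ be totally real of degree $d$, and $E/F$ a CM extension. Let $W=E$ carry a form $Q_F=\alpha\Nm_{E/F}$ that is negative definite at the given real place and positive definite at the others. Suppose that $V=V_\circ\oplus W$ orthogonally, with $Q=\tr Q_F$ on $W$. The two orientations of $W\otimes_F\R$ give points $z_0=z_0^+$ and $z_0^-$. If $T_W$ is the preimage of $\operatorname{Res}_{F/\Q}\SO(W)$ in $\operatorname{GSpin}(V)$, the associated CM cycle is
\[
Z(W)=\{z_0^\pm\}\times\mathcal C,\qquad \mathcal C=T_W(\Q)\backslash T_W(\hat\Q)/K_W,\qquad K_W=K\cap T_W(\hat\Q).
\]
By Shimura reciprocity, $\operatorname{Gal}(\overline\Q/E)$ acts on it through a homomorphism $\sigma\mapsto h_\sigma\in\mathcal C$. Throughout we assume that
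\begin{equation}\label{eq:hyp}
Z(W)\cap Z_f=\emptyset,\qquad\text{and}\qquad c(0,0)=0\ \text{ if } r=0 .
\end{equation}
The first condition says that $c(-Q(x),x)=0$ for all nonzero $x\in V_\circ$. Fix a $\Q$-basis $\omega_1,\dots,\omega_d$ of $F$. If $F$ is quadratic of discriminant $D$, take $(\omega_1,\omega_2)=(1,\sqrt D)$.

\begin{theorem}[Algebraicity]\label{thm:main}
There are an integer $\kappa>0$ and maps $\alpha_j:\mathcal C\to (E^{\mathrm{ab}})^\times$ satisfying $\sigma(\alpha_j(h))=\alpha_j(h_\sigma h)$ such that
\[
\Phi^r_f([z_0,h])=\frac1\kappa\sum_{j=1}^d\omega_j\log|\alpha_j(h)|\qquad\text{for all }h\in\mathcal C.
\]
If $n=d=2$, we can take $\alpha_j=1$ for $j\equiv r\bmod 2$. In particular, Conjecture \ref{conj} holds.
\end{theorem}

To state the factorization, write $t_1=t$ and $t_2=\tr t-t$ for $t\in F$, and set
\begin{align*}
C(X,Y)&=\sum_{s=0}^r\binom rs\binom{r+n/2-1}{s}(-X)^sY^{r-s},\\
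\beta_f(w)&=\sum_{x\in V_\circ}Q(x)^r\,c(-Q(x),x+w),\qquad
\phi_{x,t}(w)=c(-Q(x)-\tr t,\,x+w),
\end{align*}
where $w\in\hat W$ and $0^0=1$. Note that \eqref{eq:hyp} gives $\beta_f(0)=0$.

\begin{theorem}[Factorization]\label{thm:factor}
Let $d=2$. There are $\kappa>0$ in $\Z$ and $a_1,a_2\in F^\times$ with
\[
\Phi^r_f(Z(W))=\frac1\kappa\bigl(\log|a_1|+\sqrt D\log|a_2|\bigr),
\]
and $a_j=1$ for $j\equiv r\bmod2$ if $n=2$. For each prime $\pf$ of $F$,
\begin{equation}\label{eq:factor}
\frac{\ord_\pf a_1+\sqrt D\ord_\pf a_2}{\kappa}
=-\frac{\deg Z(W)}{\Lambda(1,\chi)}\Bigl(\delta_\pf+\sum_{x\in V_\circ,\ t\gg0}C\bigl(t_1,t_2+Q(x)\bigr)\,\tilde W_{t,\pf}(\phi_{x,t})\Bigr),
\end{equation}
with $\Lambda(1,\chi)$ and $\tilde W_{t,\pf}$ as in \S\ref{sec:SW}. The number $\delta_\pf$ depends only on $W$, $\pf$ and $\beta_f$, and it is zero if $\beta_f=0$.
\end{theorem}

\begin{remark}
For biquadratic $E$, these are Theorems 1.5 and 1.2 of \cite{BLY}. For general $E$, Theorem \ref{thm:main} proves the conjecture stated by Li in the introduction of \cite{Li23}.
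\end{remark}

\begin{remark}\label{rmk:delta}
The term $\delta_\pf$ is absent from \cite[(5.6)]{BLY}. For $n=2$ we have $\beta_f=0$ whenever $r>0$ or $f$ has no constant term, which are the cases considered there. For $n>2$, the proof in \cite{BLY} uses the vanishing of $c(-Q(x),x+w)$ for all $w$, which also gives $\beta_f=0$. However, \eqref{eq:hyp} implies this vanishing only for $w=0$, and Example \ref{ex} shows that $\delta_\pf$ cannot be omitted in general.

In \cite{BLY} the polynomial $C$ appears expanded in Legendre polynomials, and the normalization differs from ours by a factor $2$ and the sign of their argument. As a check of our constant, take $r=0$, $f=j-744$ and discriminants $-7,-8$. Then \eqref{eq:factor} gives the valuations of the known value $-4\log|j(z_1)-j(z_2)|=-4\log(5^3\cdot7\cdot13)$.
\end{remark}

\subsection{Comparison with Earlier Work}
The case of Conjecture \ref{conj} in which $d_1d_2$ is a square was proved conditionally by Zhang \cite{Zha97}, and then by Viazovska \cite{Via11} and Bruinier--Ehlen--Yang \cite{BEY21} with theta lifts. Geometric approaches give special cases or conditional results \cite{Mel08,BrF25,DK25}.

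The known proof of the remaining case has two halves. Li \cite{Li23} treats the difference of two CM values. He constructs real-analytic Hilbert modular forms from a vanishing theorem on toroidal compactifications, and applies Bruinier's lift of Whittaker forms \cite{Bru12}. That lift is the logarithm of a rational function up to an unknown constant, which is why only differences are obtained. The average over $Z(W)$ is then computed in \cite{BLY}. This uses a Doi--Naganuma lift of a deformed theta integral, the Siegel--Weil formula for $\mathrm O(3,3)$, two local matching theorems, and rationality results for Millson lifts and mock theta functions.

Our proof of Theorem \ref{thm:main} uses neither half, and no Eisenstein series. Its closest relative is \cite{Li23}, from which we take the idea of enlarging $W$ by a definite $F$-space and dividing by a theta series only along the diagonal. There are two new points. We integrate over the ordinary modular curve, where the Stokes argument of Bruinier--Funke \cite{BF04} applies directly. We also make the lift odd under an involution, which determines the unknown constant.

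For Theorem \ref{thm:factor} we keep one idea from \cite{CL20,BLY}, namely integrating a logarithm over a fundamental domain for the units. We apply it to the split plane over $F$, where the matching is explicit. Theta integrals for split planes were used for Eisenstein series in \cite{Li17,BCG20,Bra23}, and our kernel is a Kudla--Millson form with coefficients in the sense of \cite{FM06}.

\subsection{Strategy of Proof}
Let $P=F^4$ with the sum of four squares. It has a theta series whose diagonal restriction is a product of $\eta$ and Jacobi theta functions, and so has no zero. This series is odd under a sign change $\iota$ at the prime $3$. Dividing by it, we write $\Phi^r_f([z_0,h])$ as a value of a theta lift $\tilde\Phi$ on the Shimura variety of $W\oplus P$. The function $\tilde\Phi$ is pluriharmonic for every $r$, and the variety has first Betti number zero. So $\tilde\Phi$ is a combination of logarithms of rational functions, up to a locally constant function. Since $\tilde\Phi$ is odd under $\iota$, and $\iota$ preserves each connected component, the constant disappears.

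\subsection{Organization}
Section \ref{sec:prelim} fixes notation. Section \ref{sec:aux} studies $\tilde\Phi$. Section \ref{sec:flat} is needed only for the valuations \eqref{eq:factor}. The theorems are proved in Section \ref{sec:proofs}.

\section{Preliminaries}\label{sec:prelim}
We write $\tau=u+iv$, $\e(x)=e^{2\pi ix}$ and $q=\e(\tau)$. The symbol $\CT$ denotes the constant term of a $q$-series.

\subsection{Theta Functions in Two Variables}
The group $\Gamma=\mathrm{Mp}_2(\Z)$ acts on $\Sc(\hat V)$ by the Weil representation. It acts through a finite quotient on the span $\Sc(L)$ of the characteristic functions of the cosets in $\hat L^\vee/\hat L$. By McGraw \cite{McG03}, each space $M^!_{k,L}$ has a basis with rational Fourier coefficients. So in negative weight a rational principal part forces all coefficients to be rational.

A function defined near the diagonal of $\Hb^2$ has \emph{weight} $(k_1,k_2)$ if it transforms under the diagonal action of $\Gamma$ with the factor $(c\tau_1+d)^{k_1}(c\tau_2+d)^{k_2}$. It has weight $(k_1,k_2)^*$ if there is a further factor $(c\bar\tau_1+d)^2$. For functions with values in $\Sc(\hat V)$ we include the Weil representation, and for theta series, which are linear forms on $\Sc(\hat V)$, its dual. A superscript $\Delta$ denotes restriction to the diagonal.

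We will use rational spaces $V_\circ\oplus U$, where $U$ is an $F$-quadratic space with its trace form. Over $\R$ such a space is the orthogonal sum of $V_1=U\otimes_F\R$ and a complement $V_2$. Write $Q=Q_1+Q_2$ accordingly. On rational vectors, $Q_1$ and $Q_2$ take values in $F$. Put
\[
\qq^x=\e\bigl(Q_1(x)\tau_1+Q_2(x)\tau_2\bigr).
\]
Schwartz functions on $V_1,V_2$ of weights $k_1,k_2$, moved to $\tau_1,\tau_2$ by the Weil representation, give a theta series of weight $(k_1,k_2)$. This is just the $\Gamma$-invariance of the theta distribution. For example, let $V_1$ have signature $(p,2)$ and let $V_2$ be positive definite. For a negative plane $z\subset V_1$, put
\[
\rho(x,z)=-Q(x_z)\ge0,\qquad k(x,z)=v_1^{-1}e^{-4\pi v_1\rho(x,z)}\qq^x .
\]
Then $\sum_x\phi(x)k(x,z)$ is $v_1^{-2}$ times a Siegel theta series, and it has weight $(\frac12\dim V_1,\frac12\dim V_2)^*$.

\subsection{Differential Operators and Higher Green Functions}
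Let $D_j=\frac1{2\pi i}\partial_{\tau_j}$, and let $R_j$ be the raising operator in $\tau_j$, which is $2i\partial_{\tau_j}+k/v_j$ in weight $k$. The Rankin--Cohen bracket for the weights $(1,n/2)$ is
\[
[A]=\bigl(C(D_1,D_2)A\bigr)^\Delta .
\]
It sends weight $(1,n/2)$ to weight $1+n/2+2r$, and it is unchanged if each $D_j$ is replaced by $-R_j/4\pi$ \cite[\S5.2]{Zag08}. These are identities of differential operators, so they apply to smooth $A$. Multiplication by $v^2$ intertwines the raising operators of weights $k$ and $k-2$. Hence
\begin{equation}\label{eq:RC}
v^2[v_1^{-2}A]=(-4\pi)^{-r}\bigl(C(R_1,R_2)A\bigr)^\Delta ,
\end{equation}
where the raising operators start in weight $(-1,n/2)$.

Let $\Fc_T$ be the standard fundamental domain truncated at height $T$. The higher Green function is
\begin{equation}\label{eq:lift}
\Phi^r_f([z,h])=(-4\pi)^{-r}\lim_{T\to\infty}\int_{\Fc_T}\sum_{x\in V}f(\tau,h^{-1}x)\,R^r\bigl(v\,\e(Q(x_z)\bar\tau+Q(x_{z^\perp})\tau)\bigr)\frac{du\,dv}{v^2}.
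\end{equation}
For $U=W$, the function $v_1^2k(x,z_0)=v_1\e(Q_1(x)\bar\tau_1+Q_2(x)\tau_2)$ is killed by $R_1$. Since $C(0,Y)=Y^r$, equation \eqref{eq:RC} gives
\begin{equation}\label{eq:CM}
\Phi^r_f([z_0,h])=\lim_{T\to\infty}\int_{\Fc_T}\sum_{x\in V}f(\tau,h^{-1}x)\,[k(x,z_0)]\,du\,dv .
\end{equation}
For a smooth scalar-valued $A$ of weight $2$ on $\Hb$, Stokes' theorem reads
\begin{equation}\label{eq:Stokes}
\int_{\Fc_T}-2i\,\partial_{\bar\tau}A\;du\,dv=\int_0^1A(u+iT)\,du .
\end{equation}

\subsection{Whittaker Functions}\label{sec:SW}
This subsection is used only for Theorem \ref{thm:factor}. Let $d=2$, $\chi=\chi_{E/F}$ and $\Lambda(1,\chi)=\sqrt{D_E/D}\,L(1,\chi)/\pi^2$, where $D_E$ is the discriminant of $E$. For a prime $\qf$ of $F$ and $\phi_\qf\in\Sc(W_\qf)$, let $\Phi_\qf(g,s)$ be the standard section of the principal series $I(s,\chi_\qf)$ of $\SL_2(F_\qf)$ with $\Phi_\qf(g,0)=(\omega(g)\phi_\qf)(0)$. With the standard additive character $\psi$ and self-dual measures, put
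\[
W_{t,\qf}(s)=\int_{F_\qf}\Phi_\qf\Bigl(\begin{pmatrix}0&-1\\1&b\end{pmatrix},s\Bigr)\psi_\qf(-tb)\,db,\qquad t\in F^\times .
\]
Fix $\pf$. Let $s_\pf=s$, and $s_\qf=0$ for $\qf\ne\pf$. Define linear forms in $\phi=\otimes\phi_\qf$ by
\[
W_t(s,\phi)=\sqrt{D_E/D}\prod_\qf L(1,\chi_\qf)W_{t,\qf}(s_\qf),\qquad
\tilde W_{t,\pf}(\phi)=\frac{4\,W_t'(0,\phi)}{\log\Nm\pf}.
\]
We have $W_{t,\qf}(0)=0$ if $W_\qf$ does not represent $t$. For $t\gg0$ the set $\operatorname{Diff}(W,t)$ of such $\qf$ has odd size, so $W_t(0,\phi)=0$. Moreover $\tilde W_{t,\pf}$ vanishes unless $\operatorname{Diff}(W,t)=\{\pf\}$, and then it is the quantity $\tilde W_t$ of \cite{BLY}.

The Siegel--Weil formula for $W$ (see \cite[\S4]{BKY12}) says that the mean of the theta series over $h\in\SO(W)(F)\backslash\SO(W)(\hat F)$ is half the Eisenstein series at $s=0$. The two real places contribute $(2\pi i)(-2\pi i)$ to its Fourier coefficients. Therefore
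\begin{equation}\label{eq:SW}
\operatorname*{mean}_h\sum_{w\in W}\phi(h^{-1}w)k(w,z_0)=\frac1{v_1}\Bigl(\phi(0)+\frac2{\Lambda(1,\chi)}\sum_{t_1<0<t_2}W_t(0,\phi)\,\e(t_1\bar\tau_1+t_2\tau_2)\Bigr).
\end{equation}

\section{Theta Lift to an Auxiliary Shimura Variety}\label{sec:aux}

\subsection{Inverting an Odd Theta Series}
Let $P=F^4$ with the sum of four squares. Let $\iota\in\SO(P)(\hat F)$ be $\operatorname{diag}(-1,-1,1,1)$ at the places above $3$ and the identity elsewhere. It has trivial spinor norm, so it lifts to $\operatorname{Spin}(P)(\hat F)$.

\begin{lemma}\label{lem:inverse}
For some even lattice $M\subset P$, there is an $\Sc(M)$-valued holomorphic function $\Upsilon$ of weight $(-2,2-2d)$ near the diagonal of $\Hb^2$ with the following properties.
\begin{enumerate}
\item[(i)] $\Upsilon(\iota y)=-\Upsilon(y)$ for $y\in\hat P$. In particular $\Upsilon(0)=0$.
\item[(ii)] $\sum_{y\in P}\Upsilon(y)\qq^y=1$.
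\item[(iii)] Each $(D_1^iD_2^j\Upsilon)^\Delta$ is a Laurent series in a root of $q$ with coefficients in $F$. If $d=2$, conjugating the coefficients interchanges $i$ and $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a $\Q$-basis $e_1,\dots,e_{4d}$ of $P$, orthogonal for the trace form, with $n_i=Q(e_i)\in\Z$. Take each $e_i$ in one of the four summands, and $e_1$ in the first. Let $\phi(\sum y_ie_i)=\bigl(\frac{12}{y_1}\bigr)$ if all $y_i\in\hat\Z$, and $\phi=0$ otherwise. Then $\phi\in\Sc(M)$ for $M=\bigoplus 12\Z e_i$, and $\iota\phi=-\phi$. By the Jacobi triple product,
\[
\theta(\tau,\phi):=\sum_{y\in P}\phi(y)q^{Q(y)}=2\eta(24n_1\tau)\prod_{i\ge2}\sum_{m\in\Z}q^{n_im^2}
\]
has no zero in $\Hb$. Every $\phi'$ in the finite $\Gamma$-orbit of $\phi$ is then odd under $\iota$, and $\theta(\tau,\phi')$ has no zero. Let $g$ be the average of $\phi'/\theta(\tau,\phi')$ over this orbit. Then $g\in M^!_{-2d,M}$ and
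\[
\iota g=-g,\qquad \sum_{y\in P}g(\tau,y)q^{Q(y)}=1 .
\]
These are rational linear conditions on the Fourier coefficients. By McGraw's theorem they have a solution $g$ with rational coefficients. For this $g$, set
\[
G_j=\sum_{y\in P}g(\tau_j,y)\qq^y,\qquad \Upsilon=\frac12\Bigl(\frac{g(\tau_1)}{G_1}+\frac{g(\tau_2)}{G_2}\Bigr).
\]
The theta series of $P$ has weight $(2,2d-2)$, which gives the weight of $\Upsilon$. Parts (i) and (ii) are clear. Since $G_j^\Delta=1$, the derivatives of $\Upsilon$ on the diagonal are polynomials in those of $g$ and $G_j$. If $d=2$, conjugation interchanges $Q_1(y)$ and $Q_2(y)$, and so has the same effect on $\Upsilon$ as interchanging $\tau_1$ and $\tau_2$. This proves (iii).
\end{proof}

\subsection{The Lift}
Put $U=W\oplus P$ and $H=\operatorname{Res}_{F/\Q}\SO(U)$. Let $\Db$ be the space of oriented negative planes in $U\otimes_F\R$, which has signature $(4,2)$. For $x=x_V+x_P\in\hat V\oplus\hat P$, define
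\[
\Lc_x(A)=f(\tau,x_V)\,[\Upsilon(x_P)A].
\]
For $(z,h)\in\Db\times H(\hat\Q)$, put
\[
I(\tau;z,h)=\sum_{x\in V\oplus P}\Lc_{h^{-1}x}\bigl(k(x,z)\bigr),\qquad
\tilde\Phi(z,h)=\lim_{T\to\infty}\int_{\Fc_T}I(\tau;z,h)\,du\,dv .
\]
Choose a neat compact open subgroup $K_U\subset H(\hat\Q)$ that is normalized by $\iota$ and fixes $\Sc(L\oplus M)$ pointwise. Where it is defined, $\tilde\Phi$ is a function on
\[
X=H(\Q)\backslash\Db\times H(\hat\Q)/K_U .
\]
It is real because $\overline{I(\tau)}=I(-\bar\tau)$. By Lemma \ref{lem:inverse}(i),
\begin{equation}\label{eq:odd}
\tilde\Phi(z,h\iota)=-\tilde\Phi(z,h).
\end{equation}

The operator $D_1$ acts on functions of $v_1$ as $-\frac1{4\pi}\partial_{v_1}$. So for any smooth $b$, the constant term in $u$ of $\Lc_{h^{-1}x}(b(v_1)\qq^x)$ is
\begin{equation}\label{eq:ci}
\sum_{i=0}^rc_i(x,h)\,b^{(i)}(v),\qquad\text{where}\quad c_0(x,h)=\CT\Lc_{h^{-1}x}(\qq^x)\in F,
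\end{equation}
and the $c_i$ do not depend on $b$. Fix $h$, and call $x$ \emph{relevant} if some $c_i(x,h)\ne0$. Relevant vectors lie in a lattice, have $x_P\ne0$, and satisfy $Q(x)\le m_0$ for a constant $m_0$. Since $Q+2\rho(\cdot,z)$ is positive definite, they satisfy
\begin{equation}\label{eq:growth}
\rho(x,z)\ge c\|x\|^2-m_0/2,\qquad c_i(x,h)=O(e^{\epsilon\|x\|^2})\quad\text{for all }\epsilon>0,
\end{equation}
with $c>0$ locally uniform in $z$. The second bound holds because the $q$-series involved converge on all of $\Hb$.

\begin{proposition}\label{prop:lift}
Let $z_*\in\Db$, and let $\Sigma$ be the finite set of relevant $x$ with $\rho(x,z_*)=0$. There is a smooth function $S$ near $z_*$ such that
\begin{align}
\tilde\Phi(z,h)&=S(z)+\sum_{x\in\Sigma}c_0(x,h)\,\Gamma(0,4\pi\rho(x,z)),\label{eq:sing}\\
\int_{\Fc_T}I(\tau;z_*,h)\,du\,dv&=S(z_*)+\sum_{x\in\Sigma}c_0(x,h)\log T+o(1).\label{eq:on}
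\end{align}
Away from the divisors $\rho(x,z)=0$ with $x$ relevant, $\tilde\Phi$ is pluriharmonic.
\end{proposition}

\begin{proof}
The integral over $\Fc_1$ is smooth in $z$. By \eqref{eq:ci}, the rest of the integral over $\Fc_T$ is
\[
\sum_x\sum_ic_i(x,h)\int_1^T\partial_v^i\bigl(v^{-1}e^{-4\pi v\rho(x,z)}\bigr)dv .
\]
By \eqref{eq:growth}, the terms with $x\notin\Sigma$ converge near $z_*$, with all derivatives, as $T\to\infty$. A term with $x\in\Sigma$ and $i\ge1$ tends to its boundary value at $v=1$, which is smooth in $z$. The terms with $x\in\Sigma$ and $i=0$ give the sums in \eqref{eq:sing} and \eqref{eq:on}.

By \cite[Theorem 4.4]{BF04}, we have $dd^ck(x,z)=2i\partial_{\bar\tau_1}k_{KM}(x,z)$. Here the Kudla--Millson form $k_{KM}$ is $e^{-4\pi v_1\rho(x,z)}\qq^x$ times a polynomial in $\sqrt{v_1}\,x$ with values in $(1,1)$-forms, and its theta series has weight $(3,n/2+2d-2)$. After multiplication by $\Upsilon$ the weight is $(1,n/2)$. Hence $I_{KM}=\sum_x\Lc_{h^{-1}x}(k_{KM}(x,z))$ has weight $2$. Since $f$ and $\Upsilon$ are holomorphic and $k_{KM}$ is holomorphic in $\tau_2$, we have $dd^cI=2i\partial_{\bar\tau}I_{KM}$. By \eqref{eq:Stokes},
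\[
dd^c\tilde\Phi=-\lim_{T\to\infty}\int_0^1I_{KM}(u+iT)\,du .
\]
If $\rho(x,z)>0$ for all relevant $x$, this limit is zero by \eqref{eq:ci} and \eqref{eq:growth}.
\end{proof}

\subsection{Rationality of the Lift}
We use the following standard facts; see \cite{Del79}, \cite{Kud97} and \cite[\S2]{Bru12}. The variety $X$ has a canonical model over $F$, and it is projective if $d>1$. The involution $\iota:[z,h]\mapsto[z,h\iota]$ is defined over $F$. For $t\gg0$ and a $K_U$-invariant rational Schwartz function $\varphi$ on $\hat U$, the special divisor $Z(t,\varphi)$ is defined over $F$. Its pullback to $\Db\times\{h\}$ is
\[
\sum_{w\in U,\ Q_F(w)=t}\varphi(h^{-1}w)\,\{z:z\perp w\}.
\]

For $t\gg0$ and $w\in\hat U$, put
\[
m_t(w)=\sum_{x\in V_\circ}\CT\Lc_{x+w}\bigl(\e(t_1\tau_1+(t_2+Q(x))\tau_2)\bigr)=\sum_j\omega_j\,m_{t,j}(w),
\]
with $m_{t,j}(w)\in\Q$. Let $Z_j=-2\sum_{t\gg0}Z(t,m_{t,j})$. This sum is finite, since only those $t$ contribute that have bounded trace and lie in a fixed lattice. We have $\iota^*Z_j=-Z_j$.

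The function $\Gamma(0,4\pi\rho)+\log\rho$ is analytic at $\rho=0$. Also $\rho(x,z)$ is a smooth positive multiple of $|(x,\mathfrak z)|^2$, where $\mathfrak z$ is an isotropic vector spanning $z$ and depending holomorphically on it. Proposition \ref{prop:lift} therefore says that, locally on $X$,
\begin{equation}\label{eq:local}
\tilde\Phi=\sum_j\omega_j\log|\text{local equation of }Z_j|+\text{a pluriharmonic function}.
\end{equation}

\begin{proposition}\label{prop:rational}
There are an integer $\kappa>0$ and rational functions $\Psi_j$ on $X$, defined over $F$, such that $\operatorname{div}\Psi_j=\kappa Z_j$ and $\kappa\tilde\Phi=\sum_j\omega_j\log|\Psi_j|$. If $Z_j=0$, then $\Psi_j=1$.
\end{proposition}

\begin{proof}
The fundamental group of a component of $X$ is a lattice in $\SO(4,2)^0$, which is almost simple of real rank $2$. By Kazhdan's theorem \cite{Kaz67}, its abelianization is finite.

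We first find $\kappa_0>0$ and rational functions $\Psi^0_j$ with divisors $\kappa_0Z_j$ such that $\kappa_0\tilde\Phi-\sum\omega_j\log|\Psi_j^0|$ is locally constant. Suppose $d>1$. By \eqref{eq:local} and the Poincar\'e--Lelong formula, $\sum\omega_j[Z_j]=0$ in $H^2(X,\R)$. So each $[Z_j]$ vanishes in $H^2(X,\Q)$. As $H^1(X,\Oc_X)=0$, a multiple of $Z_j$ is principal. The difference in question is then pluriharmonic on a compact manifold, hence locally constant.

Suppose $d=1$. The components of $\Db$ are simply connected, so on each of them \eqref{eq:local} writes a multiple of $\tilde\Phi/\omega_1$ as $\log|\Psi|$ with $\Psi$ meromorphic. The function $\Psi$ transforms by a character of the fundamental group, so a power of it descends to $X$. The Baily--Borel compactification is normal and projective, with boundary of codimension at least $3$. Hence meromorphic functions on $X$ are rational, and holomorphic ones are locally constant.

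Next, $\iota$ preserves every component of $X$. Indeed, $h\iota h^{-1}$ lifts to $\operatorname{Spin}(U)(\hat F)$. By strong approximation, $h\iota\in\gamma hK_U$ for some $\gamma$ in the image of $\operatorname{Spin}(U)(F)$. Thus $[z,h\iota]=[\gamma^{-1}z,h]$, and $\gamma$ preserves the components of $\Db$ because $\operatorname{Spin}(4,2)$ is connected.

Now put $\Psi_j=\Psi^0_j/\iota^*\Psi^0_j$ and $\kappa=2\kappa_0$. Locally constant functions are $\iota$-invariant, so \eqref{eq:odd} gives
\[
\kappa\tilde\Phi=\kappa_0(\tilde\Phi-\iota^*\tilde\Phi)=\sum_j\omega_j\log|\Psi_j| .
\]
The divisor $\kappa_0Z_j$ determines $\Psi_j^0$ up to a locally constant factor, and so determines $\Psi_j$ exactly. Since $Z_j$ and $\iota$ are defined over $F$, the function $\Psi_j$ is fixed by $\operatorname{Aut}(\Cb/F)$.
\end{proof}

\section{Theta Integral for the Split Plane}\label{sec:flat}
In this section $d=2$, the prime $\pf$ is fixed, and $\ve>1$ generates the totally positive units of $\Oc=\Oc_F$. We compute $\Phi^r_f(Z(W))$ modulo $\overline\Q\log\ve$.

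\subsection{Matching Schwartz Functions}
Give $F^2$ the form $Q_F(a,b)=ab$. Over $\Q$ it is the orthogonal sum of the hyperbolic planes $\Q^2$ and $\sqrt D\,\Q^2$. Call $\phi\in\Sc(\hat\Q^2)$ \emph{balanced} if $\int\phi(a,0)\,da=\int\phi(0,b)\,db=0$. After shrinking $L$, we may assume that $L=L_\circ\oplus L_W$.

\begin{lemma}\label{lem:match}
There is a $\Gamma$-equivariant linear map $\Sc(L_W)\to\Sc(\hat F^2)$, $\phi\mapsto\phi^\sharp$, defined over $\overline\Q$, with the following properties. The function $\phi^\sharp$ is invariant under $(a,b)\mapsto(\ve a,b/\ve)$, it is a sum of tensor products of two balanced functions, and
\begin{equation}\label{eq:match}
W_t(s,\phi)=\sum_{a\in F^\times/\ve^\Z}\sgn(a_1a_2)\,\phi^\sharp(a,t/a)\,|a|_\pf^s\qquad(t\in F^\times).
\end{equation}
\end{lemma}

\begin{proof}
We use Godement sections. Choose a finite set $S\ni\pf$ of primes outside which all data are unramified. For $\qf\notin S$, let $\varphi_\qf=\cha(\Oc_\qf^2)$. For $\qf\in S$, let $\varphi_\qf$ be supported on the primitive vectors of $\Oc_\qf^2$, with $\varphi_\qf((0,1)k)=\Phi_\qf(k,0)$ for $k\in\SL_2(\Oc_\qf)$. By the Iwasawa decomposition, with $\Oc_\qf^\times$ of volume one,
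\[
\int_{F_\qf^\times}\varphi_\qf((0,a)g)\chi_\qf(a)|a|^{1+s}d^\times a
\]
equals $\Phi_\qf(g,s)$ for $\qf\in S$, and $L(1+s,\chi_\qf)\Phi_\qf(g,s)$ otherwise. The partial Fourier transform $\hat\varphi(a,b)=\int\varphi(a,x)\psi(-bx)\,dx$ turns right translation into the Weil representation of $F^2$. So $\phi\mapsto\hat\varphi$ is equivariant, and substitution in the Whittaker integrals gives
\begin{equation}\label{eq:God}
W_t(s,\phi)=c\int_{\hat F^\times}\hat\varphi(a,t/a)\chi(a)|a|_\pf^s\,d^\times a
\end{equation}
with a constant $c\in\overline\Q^\times$. The integrand is compactly supported and $\hat\Oc^\times$-invariant.

We now apply the usual smoothing at an auxiliary prime. Take a split prime $\ell=\lf\lf'$ that is prime to $2D$ and $S$. Replace the component of $\hat\varphi$ at $\ell$ by
\[
\cha(\Oc_\ell\times\Oc_\ell)-\ell\cha(\lf\Oc_\ell\times\lf^{-1}\Oc_\ell).
\]
This multiplies the integral \eqref{eq:God} by $1-\ell\chi(\lf)\ne0$. If $b\in\Q_\ell$ or $b\in\sqrt D\,\Q_\ell$, then $b\in\lf^{-1}\Oc_\ell$ exactly when $b\in\Oc_\ell$. For such $b$, the new function has integral zero in $a$ along every line of direction $1$ or $\sqrt D$. Repeat this at a second prime with $a$ and $b$ interchanged. Then $\hat\varphi$ is balanced in each of the two planes.

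Finally, choose ideles $\nu$ representing the ideal classes and prime to $\pf$. Since $\chi$ restricts to $\sgn(a_1a_2)$ on $F^\times\subset\hat F^\times$, a suitable algebraic multiple of $\sum_\nu\chi(\nu)\hat\varphi(\nu a,b/\nu)$ satisfies \eqref{eq:match}.
\end{proof}

Let $f^\sharp$ be the result of applying $\sharp$ to $f$ in the variable $w\in\hat W$. It is a weakly holomorphic form for $V^\sharp=V_\circ\oplus F^2$ with algebraic coefficients. On $V^\sharp$ we have $Q_1=a_1b_1$ and $Q_2=a_2b_2+Q(x_\circ)$.

\subsection{The Theta Integral}
Let $\Delta$ be the Laplacian of $V^\sharp(\R)$, so that a plane with form $ab$ contributes $2\partial_a\partial_b$. Let $\Ec_j$ be the Euler operator of $V_j$. The Weyl algebra has an automorphism, written with a hat, that fixes the derivatives and sends the linear form $(e,\cdot)$ to $(e,\cdot)-\frac1{4\pi}\partial_e$. Put $\Nc_j=\hat\Ec_j$. Then
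\begin{equation}\label{eq:hat}
\Nc:=\Nc_1+\Nc_2=\Ec_1+\Ec_2-\frac\Delta{4\pi},\qquad \hat Q_j=Q_j-\frac{\Ec_j+\Nc_j+\dim V_j}{8\pi}.
\end{equation}
Write $C$ for $C(Q_1,Q_2)$, and $C_1,C_2$ for the partial derivatives of $C(X,Y)$ at $(Q_1,Q_2)$. From $\Delta Q_j^s=s(2s-2+\dim V_j)Q_j^{s-1}$ one checks that $C$ is harmonic. Applying the automorphism to the product rule gives
\begin{equation}\label{eq:comm}
\Delta\hat C=\hat C\Delta+2\hat C_1\Nc_1+2\hat C_2\Nc_2,\qquad \Nc\hat C=\hat C(\Nc+2r).
\end{equation}
If $pe^{-2\pi Q}$ is a Schwartz function, put
\[
\theta(p)=v^{-r}\sum_{x\in V^\sharp}f^\sharp(\tau,x)\,p(\sqrt v\,x)\,q^{Q(x)} .
\]
If also $\Nc p=2rp$, then $\theta(p)$ has weight $2$ by Vign\'eras' criterion \cite{Vig77}, and differentiation gives
\begin{equation}\label{eq:lower}
-2i\partial_{\bar\tau}\theta(p)=\frac1{8\pi v}\,\theta(\Delta p).
\end{equation}

On one real hyperbolic plane, and for $s>0$, use the coordinates $\xi=bs-a/s$ and $\eta=bs+a/s$. Then
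\begin{equation}\label{eq:plane}
s\hat b-\hat a/s=\xi+\tfrac1{2\pi}\partial_\xi,\qquad s\hat b+\hat a/s=\eta-\tfrac1{2\pi}\partial_\eta .
\end{equation}
The first operator kills $e^{-\pi\xi^2}$. The functions $\eta e^{-\pi\xi^2}$ and $\xi e^{-\pi\xi^2}$ have eigenvalues $0$ and $-2$ under $\hat a\partial_a+\hat b\partial_b$.

View $a$ and $b$ as vectors in $F\otimes\R=\R^2$. On the cone of positive definite symmetric $2\times2$ matrices $y$, define
\[
(\xi_1,\xi_2)=yb-y^{-1}a,\qquad \Omega=e^{-\pi|\xi|^2}d\xi_1\wedge d\xi_2 .
\]
Let $A$ be the flat of diagonal matrices $\operatorname{diag}(y_1,y_2)$, oriented by $dy_1\wedge dy_2$. Let $B$ be the flat of matrices with eigenvectors $1,\sqrt D\in F$, with eigenvalues $s_1,s_2$. In orthonormal eigencoordinates, the restriction of $\Omega$ to either flat is a product of two forms $\eta e^{-\pi\xi^2}ds/s$. So $\Nc\Omega=0$ on both flats. They meet in the ray of scalar matrices. Put
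\[
A^+=\{1\le y_1/y_2\le\ve^2\}\subset A,\qquad B^+=\{s_1\ge s_2\}\subset B .
\]
Thus $A^+$ is a fundamental domain for $\ve^\Z$. Orient $B^+$ so that it induces the same orientation on the ray as $A^+$ does. Define
\begin{equation}\label{eq:Xi}
\Xi(\tau)=\int_{A^+}\log y_1\cdot\theta(\hat C\Omega)+\log\ve\int_{B^+}\theta(\hat C\Omega).
\end{equation}

\begin{proposition}\label{prop:Xi}
We have $\displaystyle\Phi^r_f(Z(W))=\frac{4\deg Z(W)}{\Lambda(1,\chi)}\lim_{v\to\infty}\int_0^1\Xi(u+iv)\,du$.
\end{proposition}

\begin{proof}
If $\phi$ is balanced and $p$ is a Schwartz function, then $\sum\phi(a,b)p(a/s,bs)$ decreases rapidly as $s\to\infty$ or $s\to0$, by Poisson summation in $a$ or in $b$. So, for fixed $\tau$, all the theta forms in this proof decrease rapidly on $B$. The same argument with $a,b\in F$ applies on $A^+$. Hence $\Xi$ converges and has weight $2$, and there are no boundary terms at infinity.

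For a coordinate $e\in\{a_j,b_j\}$, Cartan's formula gives $\partial_e\Omega=d\Omega_e$, where $\Omega_e=e^{-\pi|\xi|^2}(\partial_e\xi_1\,d\xi_2-\partial_e\xi_2\,d\xi_1)$. By \eqref{eq:comm}, we have $\Delta\hat C\Omega=8\pi\,d\Omega'$ on the whole cone, where
\[
\Omega'=\frac1{4\pi}\sum_{j=1}^2\Bigl(\hat C\,\partial_{a_j}\Omega_{b_j}+\hat C_j(\hat a_j\Omega_{a_j}+\hat b_j\Omega_{b_j})\Bigr).
\]
On $A$ the terms with $\hat C_j$ vanish by \eqref{eq:plane}, which leaves
\[
\Omega'|_A=\tfrac12\hat C\bigl(e^{-\pi|\xi|^2}(\xi_1d\xi_2-\xi_2d\xi_1)\bigr).
\]
In particular, $\theta(\Omega')|_A$ is invariant under $\ve$. Apply \eqref{eq:lower} and Stokes' theorem to \eqref{eq:Xi}. The two edges of $A^+$ contribute $-\log\ve$ times the integral of $v^{-1}\theta(\Omega')$ over the ray, and the edge of $B^+$ cancels this. Therefore
\begin{equation}\label{eq:dXi}
-2i\partial_{\bar\tau}\Xi=\frac1{2v}\int_{A^+}\theta(\hat Cp)\,\frac{dy_1dy_2}{y_1y_2},\qquad p=-\xi_1\eta_2e^{-\pi|\xi|^2}.
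\end{equation}

For any $p$ with $\Nc_jp=\lambda_jp$, put $p^\natural=v_1^{-\lambda_1/2}v_2^{-\lambda_2/2}p(\sqrt{v_1}x_1,\sqrt{v_2}x_2)\qq^x$, where $x_j\in V_j$. By \eqref{eq:hat}, $(\hat Q_jp)^\natural=-R_jp^\natural/4\pi$, with $R_j$ of weight $\lambda_j+\frac12\dim V_j$. Our $p$ has $(\lambda_1,\lambda_2)=(-2,0)$. So \eqref{eq:RC} gives
\begin{equation}\label{eq:br}
\theta(\hat Cp)=v\sum_{x\in V^\sharp}f^\sharp(\tau,x)\,[v_1^{-2}p^\natural].
\end{equation}
For $\phi\in\Sc(L_W)$, consider
\[
J(\phi)=\int_{A^+}\sum_{(a,b)\in F^2}\phi^\sharp(a,b)\,v_1^{-2}p^\natural\,\frac{dy_1dy_2}{y_1y_2}.
\]
For real $a,b\neq0$ we have $d\xi=\eta\,ds/s$, $d\eta=\xi\,ds/s$ and $\eta^2-\xi^2=4ab$. Hence
\[
\int_0^\infty\eta e^{-\pi\xi^2}\frac{ds}s=\sgn(a)1_{ab>0},\qquad
-\int_0^\infty\xi e^{-\pi\xi^2}\frac{ds}s=\sgn(a)e^{4\pi ab}1_{ab<0}.
\]
Unfolding and using \eqref{eq:match}, we find that the terms of $J(\phi)$ with $ab\ne0$ sum to
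\[
v_1^{-1}\sum_{t_1<0<t_2}W_t(0,\phi)\,\e(t_1\bar\tau_1+t_2\tau_2).
\]
So $J(\phi)$ differs from $\frac12\Lambda(1,\chi)$ times \eqref{eq:SW} by a function of $(v_1,v_2)$ alone. This function has weight $(1,1)^*$ under some $\gamma=\left(\begin{smallmatrix}1&0\\m&1\end{smallmatrix}\right)$ with $m>0$. It must vanish, because $\tau_2\mapsto-\bar\tau_2-2/m$ preserves $\operatorname{Im}\tau_2$ and $\operatorname{Im}\gamma\tau_2$ but changes $m\tau_2+1$.

By \eqref{eq:dXi} and \eqref{eq:br}, $-2i\partial_{\bar\tau}\Xi$ is thus $\frac14\Lambda(1,\chi)$ times the mean over $h$ of the integrand in \eqref{eq:CM}. Now apply \eqref{eq:Stokes}.
\end{proof}

\subsection{The Constant Term of $\Xi$}
Let $\mathcal R(v,\beta_f)$ be the right side of \eqref{eq:Xi} with $\theta(\hat C\Omega)$ replaced by $\sum\beta_f^\sharp(a,b)\Omega(\sqrt va,\sqrt vb)$, summed over $(a,b)\in F^2$ with $ab=0$.

\begin{proposition}\label{prop:limit}
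There is $\lambda\in\overline\Q$ such that, as $v\to\infty$,
\begin{multline*}
\int_0^1\Xi\,du=\frac12\sum_{x\in V_\circ,\ t\gg0}C(t_1,t_2+Q(x))\sum_{a\in F^\times/\ve^\Z}\sgn(a_1a_2)\,\phi_{x,t}^\sharp(a,t/a)\log|a^2/t|\\
+\lambda\log\ve+\mathcal R(v,\beta_f)+o(1).
\end{multline*}
\end{proposition}

\begin{proof}
The constant term in $u$ of $\theta(\hat C\Omega)$ is $\sum_xc^\sharp(x)v^{-r}(\hat C\Omega)(\sqrt v\,x)$, where $c^\sharp(x)$ is the coefficient of $q^{-Q(x)}$ in $f^\sharp(\tau,x)$. Expand $C$ in the eigencoordinates of either flat. Each term is an algebraic multiple of $Q(x_\circ)^{r-k}$ times a monomial of degree $k$ in $a$ and degree $k$ in $b$. It contributes $Q(x_\circ)^{r-k}+O(1/v)$ times a product of two measures, one for each plane. By \eqref{eq:plane}, the monomial $a^ib^j$ in one plane gives the measure
\[
\mu_{a,b}=(2\sqrt v)^{-i-j}s^{i-j}H_{i+j+1}(\sqrt v\eta)\,e^{-\pi v\xi^2}\frac{ds}s,\qquad H_l=(\eta-\tfrac1{2\pi}\partial_\eta)^l\,1 .
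\]

If $ab>0$, then $\mu_{a,b}$ concentrates at $s_0=\sqrt{a/b}$. More precisely, in the variable $\sqrt v\log(s/s_0)$ it converges in $L^1$ to a centered Gaussian of mass $\sgn(a)a^ib^j$. If $ab<0$, then $\xi^2\ge4|ab|$, and the total variation is $O(e^{-2\pi v|ab|})$. These bounds are polynomial in the coordinates. The coefficients $c^\sharp(x)$ grow subexponentially in $|Q(x)|$ and vanish when $Q(x)$ is large. So the terms having a factor with $ab<0$ tend to zero in sum. Among the other terms, only finitely many $x_\circ$ and finitely many values of $ab$ occur.

\emph{The flat $B$.} Here both planes are rational, and lattice points have algebraic coordinates. In each plane we group the terms with $ab=0$. For balanced algebraic $\phi$, put $h(x)=H_{i+j+1}(x)e^{-\pi x^2}=(-\frac1{2\pi}\partial_x)^{i+j+1}e^{-\pi x^2}$. Then
\[
\mu_0:=\sum_{ab=0}\phi(a,b)\mu_{a,b}=\frac{s^{i-j}}{(2\sqrt v)^{i+j}}\Bigl(\sum_b\phi(0,b)h(bs\sqrt v)+\sum_{a\ne0}\phi(a,0)h(a\sqrt v/s)\Bigr)\frac{ds}s .
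\]
By Poisson summation, the expression in parentheses is
\begin{equation}\label{eq:bound}
O\bigl(\min(1,s\sqrt v,\sqrt v/s)^l\bigr)\qquad\text{for every }l .
\end{equation}
Consider the range $s\le1$. If $i>0$, the total variation of $\mu_0$ there tends to zero. If $i=0$, the substitution $\sigma=s\sqrt v$ shows that it stays bounded and that $\mu_0$ concentrates at $s=0$, with mass
\[
2^{-j}\int_0^\infty\sum_b\phi(0,b)h(b\sigma)\,\sigma^{-j}\frac{d\sigma}\sigma=2^{-j}\tilde h(-j)\,\zeta(-j).
\]
(For $j=0$ note that $h(0)=0$.) Here $\zeta(z)=\sum_{b\ne0}\phi(0,b)\sgn(b)^{j+1}|b|^{-z}$ is continued analytically, and
\[
\tilde h(z)=\tfrac12(2\pi)^{-j-1}(z-1)\cdots(z-j-1)\,\pi^{(j+1-z)/2}\,\Gamma\bigl(\tfrac{z-j-1}2\bigr)
\]
is the Mellin transform of $h$. The number $\tilde h(-j)$ is rational. The number $\zeta(-j)$ is algebraic, being a combination of values of Bernoulli polynomials. The range $s\ge1$ is symmetric: it gives an algebraic mass at $\infty$ if $j=0$, and nothing otherwise.

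Thus each factor tends to a sum of algebraic point masses on $[0,\infty]$. A pair of point masses contributes $0$, $\frac12$ or $1$ times their product to the integral over $B^+$, unless both lie at $0$ or both at $\infty$. That exception forces $k=0$, and it arises exactly from the vectors with $a=0$ or $b=0$ in $F$. Up to $o(1)$, these vectors give the $B^+$-part of $\mathcal R$. Everything else contributes to $\lambda\log\ve$.

\emph{The flat $A$.} Here $i=j$ in each plane. For the sum over $(a,b)\in F^2$ with $ab=0$, Poisson summation gives \eqref{eq:bound} on $A^+$ with $s=y_1$. So a monomial of degree $k$ contributes $O(v^{-k}\log^2v)$, and up to $o(1)$ these vectors give the $A^+$-part of $\mathcal R$.

For $t=ab\ne0$, unfold $A^+$ to $A$. This replaces $\log y_1$ by the $\ve$-periodic extension of its restriction to $A^+$. Only $t\gg0$ survives in the limit, with mass $\sgn(a_1a_2)C(t_1,t_2+Q(x_\circ))$ at $y_j=\sqrt{a_j/b_j}$. At this point the periodic weight, or the mean of its two limits at a jump, is congruent to $\frac12\log|a^2/t|$ modulo $\frac12\Z\log\ve$. This gives the main term.
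\end{proof}

\section{Proofs of the Theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $h\in T_W(\hat\Q)$ act through its image in $\SO(W)(\hat F)\subset H(\hat\Q)$. For $x\in V$ and $y\in P$ we have $k(x+y,z_0)=k(x,z_0)\qq^y$. By Lemma \ref{lem:inverse}(ii), $I(\tau;z_0,h)$ is therefore the integrand of \eqref{eq:CM}. The point $[z_0,h]$ may lie on the divisors $Z_j$, so we approach it along a curve.

The rational vectors with $\rho(x,z_0)=0$ are those of $V_\circ\oplus P$, and $h$ fixes them. For $y\in P$, put
\[
m(y)=\sum_{x\in V_\circ}c_0(x+y,h)=\sum_j\omega_jm_j(y),\qquad m_j(y)\in\Q .
\]
These functions have finite support, vanish at $0$, and do not depend on $h$. For $y\ne0$ we have $m_j(y)=m_{Q_F(y),j}(y)$. By Lemma \ref{lem:inverse}(ii) again,
\[
\sum_ym(y)=\sum_{x\in V_\circ}\CT\bigl(f(\tau,x)[\qq^x]\bigr)=\beta_f(0)=0 .
\]
Hence $\sum_ym_j(y)=0$ for each $j$. Equations \eqref{eq:sing} and \eqref{eq:on} now give
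\begin{equation}\label{eq:value}
\Phi^r_f([z_0,h])=S(z_0)=\lim_{z\to z_0}\Bigl(\tilde\Phi(z,h)+\sum_ym(y)\log\rho(y,z)\Bigr).
\end{equation}

Choose $0\ne e\in P$ orthogonal to none of the finitely many relevant vectors in $V_\circ\oplus P$. For $m(y)\ne0$, put $\lambda_y=(y,e)/(e,e)\in F^\times$, using the $F$-bilinear form. Let $Y\to X$ be the Shimura curve attached to $W\oplus Fe$. It is defined over $F$ and contains the CM points $[z_0,h]$. On its symmetric domain $(y,\mathfrak z)=\lambda_y(e,\mathfrak z)$, so $\rho(y,z)=\lambda_y^2\rho(e,z)$.

Take $\Psi_j$ from Proposition \ref{prop:rational}, with $\kappa$ enlarged so that all $\kappa m_j(y)$ are integers. Near $(z_0,h)$, the function $\Psi_j$ is a unit times $\prod_y(y,\mathfrak z)^{-2\kappa m_j(y)}$. The exponents sum to zero, so $\Psi_j|_Y$ is regular and nonzero at $[z_0,h]$. Define
\[
\alpha_j(h)=\Psi_j|_Y([z_0,h])\prod_{m(y)\neq0}\lambda_y^{2\kappa m_j(y)} .
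\]
Taking the limit \eqref{eq:value} along $Y$ gives $\kappa\Phi^r_f([z_0,h])=\sum_j\omega_j\log|\alpha_j(h)|$.

The function $\Psi_j|_Y$ is defined over $F$, and the product lies in $F^\times$ and is independent of $h$. So the reciprocity law on $Y$, which is compatible with $T_W\to\operatorname{Res}_{F/\Q}\SO(W)$, shows that $\alpha_j$ is Galois equivariant with values in $E^{\mathrm{ab}}$. It is invariant under $T_W(\Q)$ and an open subgroup $K'\subset K_W$. Replace it by the product of its translates over $K_W/K'$, and multiply $\kappa$ by the index. Then $\alpha_j$ is a function on $\mathcal C$.

If $n=d=2$, then $V_\circ=0$ and $C(Y,X)=(-1)^rC(X,Y)$. By Lemma \ref{lem:inverse}(iii), the conjugate of $m_t(w)$ is $(-1)^rm_t(w)$. So for $j\equiv r\bmod2$ all $m_{t,j}$ vanish, and $\alpha_j=1$.

For Conjecture \ref{conj}, take $V=(M_2(\Q),\det)$ and $L=R_N$. With $\rho_L$ the Weil representation, the form
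\[
\mathbf f=\sum_{\gamma\in\Gamma_0(N)\backslash\SL_2(\Z)}(f|_{-2r}\gamma)\,\rho_L(\gamma)^{-1}\cha(\hat L)
\]
has principal part $\sum_{m>0}c(-m)q^{-m}\cha(\hat L)$, and hence has rational coefficients. The series expansion of the theta lift (\cite[Theorem 2.14]{Bru02}, \cite[Proposition 4.7]{BEY21}) reads $\Phi^r_{\mathbf f}=-G_{r+1,f}$ in this case. Put $E_i=\Q(z_i)$. If $E_1=E_2$, the negative plane attached to $(z_1,z_2)$ is rational, and we take it as $W$, with $F=\Q$. Otherwise, left and right multiplication make $V$ a line over the field $E=E_1\otimes E_2$, and adjunction induces complex conjugation on $E$. So $V=W$ with $F=\Q(\sqrt{d_1d_2})$, and the negative plane, being $E$-stable, is $W\otimes_F\R$. In both cases $|d_1d_2|^{r/2}G_{r+1,f}(z_1,z_2)$ is a rational multiple of $\log|\alpha|$ with $\alpha$ algebraic. Replacing $\alpha$ by a rational power of it proves the conjecture.
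\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:factor}]
By equivariance, $\prod_{h\in\mathcal C}\alpha_j(h)$ lies in $E^\times$. Let $a_j\in F^\times$ be its relative norm. Since $\Phi^r_f$ does not depend on the orientation of $z_0$, Theorem \ref{thm:main} gives all assertions except \eqref{eq:factor}.

By Baker's theorem \cite[Theorem 2.1]{Bak75}, logarithms of algebraic numbers that are linearly independent over $\Q$ remain so over $\overline\Q$. Hence $\log|a|\mapsto\ord_\pf a$ extends to a $\overline\Q$-linear form $o_\pf$ on the span of $\log|F^\times|$. It kills $\log\ve$, and it sends $\Phi^r_f(Z(W))$ to the left side of \eqref{eq:factor}. For $t\gg0$, equation \eqref{eq:match} and $W_t(0,\phi)=0$ give
\[
o_\pf\Bigl(\frac12\sum_a\sgn(a_1a_2)\phi^\sharp(a,t/a)\log|a^2/t|\Bigr)=-\frac{W_t'(0,\phi)}{\log\Nm\pf}=-\frac14\tilde W_{t,\pf}(\phi).
\]
Propositions \ref{prop:Xi} and \ref{prop:limit} show that $\lim_{v\to\infty}\mathcal R(v,\beta_f)$ exists and lies in the domain of $o_\pf$, and that \eqref{eq:factor} holds with
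\[
\delta_\pf=-4\,o_\pf\bigl(\lim_{v\to\infty}\mathcal R(v,\beta_f)\bigr).
\]
This is zero if $\beta_f=0$. Any two triples $(V_\circ,r,f)$ can be treated with the same lattice $L_W$ and the same map $\sharp$. So $\delta_\pf$ depends only on $W$, $\pf$ and $\beta_f$.
\end{proof}

\begin{example}\label{ex}
We show that $\delta_\pf$ can be nonzero under \eqref{eq:hyp}. Let $W=M_2(\Q)$ correspond to $(z_1,z_2)=(i,\frac{1+\sqrt{-7}}4)$. For $L_1=M_2(\Z)$, the lift of the constant form $\cha(\hat L_1)$ is $-\sum_i\log(\operatorname{Im}z_i\,|\eta(z_i)|^4)$ plus a constant \cite[Theorem 13.3]{Bor98}. Let $L_2$ be the conjugate lattice whose lift is the same function at $(2z_1,2z_2)$, and put $f_0=\cha(\hat L_1)-\cha(\hat L_2)$.

The points $z_1,2z_1,z_2,2z_2$ have discriminants $-4,-16,-7,-7$, all of class number one, and $\eta(2i)=2^{-3/8}\eta(i)$. So $\Phi^0_{f_0}=-\frac12\log2$ at every point of $Z(W)$. The sum in \eqref{eq:factor} is zero for $f_0$, so $\delta_\pf\ne0$ for $\pf\mid2$.

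Now let $V_\circ=E_8\otimes\Q$, $r=1$ and $f=E_6\eta^{-24}\cha(\hat E_8)\otimes f_0$, where $E_8$ is the root lattice and $E_6$ is the Eisenstein series of weight $6$. Then \eqref{eq:hyp} holds because $f_0(0)=0$, and $\beta_f=240f_0=\beta_{240f_0}$. Hence $\delta_\pf\ne0$ for $f$ as well.
\end{example}

\end{document}
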